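\documentclass[11pt]{amsart}
\usepackage[margin=3.2cm]{geometry}
\usepackage{amssymb,mathrsfs,hyperref}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem*{question}{Question}
\newtheorem*{main}{Theorem \ref{thm:main}}
\newtheorem*{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[theo]{Definition}
\newtheorem{rem}[theo]{Remark}
\renewcommand{\theenumi}{\roman{enumi}}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\B}{\mathbb B}
\newcommand{\NS}{\mathrm{NS}}
\newcommand{\Mon}{\mathrm{Mon}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\eps}{\varepsilon}

\title[Entire Lagrangians in hyperk\"ahler manifolds]{Entire Lagrangians in hyperk\"ahler manifolds\\ --- \\On the SYZ problem for irrational classes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14J42, 53C26, 32H50, 37A17}
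\keywords{hyperk\"ahler manifold, Lagrangian immersion, stable manifold}

\begin{document}
\begin{abstract}
Let $X$ be a compact hyperk\"ahler manifold of dimension $2n$ and non-maximal Picard number, which has $b_2\geq 11$ or is of generalised Kummer type. We show that $X$ contains uncountably many disjoint Lagrangian submanifolds which are injectively immersed copies of $\C^n$. They are attached to a dense set of irrational isotropic classes in the round part of the boundary of the K\"ahler cone, and Ricci-flat metrics approaching such a class shrink them as they would shrink the fibres of a Lagrangian fibration. The result covers every projective manifold of Picard number one of type $\mathrm{K3}^{[n]}$, $\mathrm{Kum}_n$ or $\mathrm{OG10}$.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}
Let $X$ be a compact irreducible hyperk\"ahler manifold of dimension $2n$, with holomorphic symplectic form $\sigma$ and Beauville--Bogomolov form $q$. It is now known exactly when $X$ carries a Lagrangian fibration. Answering a question of Beauville, Greb--Lehn--Rollenske \cite{GLR}, Hwang--Weiss \cite{HW} and Matsushita \cite{Mat14} proved that a single Lagrangian torus suffices. By the recent proofs of the SYZ conjecture \cite{EM,OAIa}, so does a non-zero rational nef class $\alpha$ with $q(\alpha)=0$.

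Both conditions are also necessary, and a general manifold, projective or not, fails them. To use a Lagrangian fibration one therefore has to deform $X$ first, and it is natural to ask what is left of the fibration on $X$ itself. In the projective case O'Grady has conjectured that $X$ is covered by Lagrangian subvarieties, see \cite{Voi}; even the existence of one such subvariety is open in general. A manifold of Picard number zero has no Lagrangian subvariety at all. On the other hand, these manifolds have a whole sphere of \emph{irrational} isotropic nef classes. Since the universal cover of a Lagrangian torus is $\C^n$, we are led to the following problem.

\begin{question}
Does $X$ admit a holomorphic Lagrangian immersion $\C^n\to X$? Do irrational isotropic nef classes have ``fibres'' of this kind?
\end{question}

We call an injective holomorphic immersion $\varphi\colon\C^n\to X$ with $\varphi^*\sigma=0$ an \emph{entire Lagrangian}. An isotropic line in $H^{1,1}(X,\R)$ is \emph{round} if all nearby positive lines are spanned by K\"ahler classes. Round lines form an open subset of the sphere of isotropic lines, which is non-empty as soon as the Picard number $\rho(X)$ is not maximal (Lemma~\ref{lem:round}).

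\begin{main}
Let $X$ be a hyperk\"ahler manifold with $\rho(X)<b_2(X)-2$, which satisfies $b_2(X)\geq 11$ or is of generalised Kummer type. Then $X$ contains uncountably many disjoint entire Lagrangians of infinite volume.

More precisely, every non-empty open set of round lines contains the line of an irrational nef class $\alpha$ with the following property. There are Ricci-flat K\"ahler forms $\omega_k$ of volume one, whose classes converge projectively to $\alpha$, and uncountably many disjoint entire Lagrangians $\varphi$ of infinite volume with $\varphi^*\omega_k\to0$ locally uniformly.
\end{main}

The last property is the one which the smooth fibres of a Lagrangian fibration have when $\alpha$ is rational \cite{GTZ}. No genericity assumption is made on the period of $X$. In particular:

\begin{corollary}
Every projective manifold of Picard number one of type $\mathrm{K3}^{[n]}$, $\mathrm{Kum}_n$ or $\mathrm{OG10}$, of any degree, contains an entire Lagrangian which lies in no subvariety of dimension $n$.
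\end{corollary}

Let us compare this with earlier work. Verbitsky \cite{Ver15,Ver17} and Kamenova--Lu--Verbitsky \cite{KLV} used the density of monodromy orbits to produce entire curves and to show that the Kobayashi pseudometric vanishes. We use the same density, but their semicontinuity arguments do not apply, because Brody's lemma has no analogue for immersions of $\C^n$. For K3 surfaces, where the Lagrangian condition is empty, entire curves abound by the Oka property \cite{XZ,OAIb}, and Koike and Uehara \cite{KU} constructed examples with an open set foliated by them. In higher dimensions, entire Lagrangians appear as stable manifolds of automorphisms of positive entropy, cf.~\cite{Can,dTD}, but the manifolds in the Corollary have finite automorphism groups. Positive currents in irrational isotropic classes were studied in \cite{FT,SSV}.

Our Lagrangians are stable manifolds as well, for an infinite chain of isomorphisms $X\cong Y_{s_0}\to Y_{s_1}\to\cdots$ between small deformations of one model $Y$. The proof has three steps. First, we show that every member of a large class of automorphisms of $Y$ becomes hyperbolic on a box of \emph{fixed} size after composition with a \emph{fixed} translation along a Lagrangian fibration. Second, Ratner's theorem allows us to select finitely many of these maps which suffice to keep the period of $X$ close to that of $Y$ for all time. The uniformity in the first step is what makes it possible to choose the translation before making this selection. Third, finiteness gives the two-sided bounds under which the theorem of Bera and Verma \cite{BV} identifies a stable manifold with $\C^n$.

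The theorem falls short of a full transcendental version of O'Grady's conjecture: we do not show that entire Lagrangians cover $X$. We also obtain only a dense set of classes $\alpha$, and the deformation type $\mathrm{OG6}$ is not treated.

\section{Preliminaries on hyperk\"ahler manifolds}
A \emph{hyperk\"ahler manifold} is a simply connected compact K\"ahler manifold whose holomorphic two-forms are the multiples of a symplectic form. We fix such a manifold $X$ with $b_2(X)\geq7$, put $\Lambda=H^2(X,\Z)$, and denote by $\mathfrak M$ the component of the moduli space of marked manifolds containing $X$. Isomorphisms act on cohomology by push-forward. If $W$ is a real quadratic space of signature $(1,k)$, we write $S(W)$ for the sphere of isotropic lines in $W$.

\subsection{Periods and walls}
We regard the period of $X'\in\mathfrak M$ as the oriented positive plane in $\Lambda_\R$ spanned by the real and imaginary parts of its symplectic form. The period map is surjective \cite{Huy}, and the monodromy group $\Mon$ has finite index in $\mathrm O(\Lambda)$, see \cite{Ver13,BL}.

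\begin{theo}[{\cite{Ver13}, \cite[Thm.~1.3]{Mar}}]\label{thm:torelli}
Let $X',X''\in\mathfrak M$. If $\gamma\in\Mon$ maps the period of $X'$ to that of $X''$ and some K\"ahler class to a K\"ahler class, then $\gamma$ is induced by an isomorphism $X'\to X''$.
\end{theo}

\begin{theo}[\cite{AV15,AV17}]\label{thm:walls}
There is a set of primitive vectors of $\Lambda$ of negative and bounded square, the \emph{wall classes}, such that the K\"ahler cone of every $X'\in\mathfrak M$ is one of the chambers cut out of the positive cone by the hyperplanes orthogonal to the wall classes in $\NS(X')$.
\end{theo}

The next lemma is a variant of an observation in \cite[Sect.~3.2]{Ver17}.

\begin{lem}\label{lem:round}
If $\rho(X)<b_2(X)-2$, then $X$ has round lines.
\end{lem}
\begin{proof}
Let $\mathcal C$ be the K\"ahler cone and $T\neq0$ the orthogonal complement of $\NS(X)$ in $H^{1,1}(X,\R)$. A segment parallel to $T$ and starting in $\mathcal C$ crosses no wall, so the open convex set $\mathcal C+T$ meets the positive cone exactly in $\mathcal C$. As $\mathcal C+T$ contains an affine line, it is not contained in the closed positive cone. Hence it contains a non-zero boundary point of that cone, and this point spans a round line.
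\end{proof}

\begin{theo}[{\cite[Sect.~2.3]{Ver17}}]\label{thm:orbits}
Let $P\subset\Lambda_\R$ be an oriented positive plane such that $R=P\cap\Lambda$ has rank at most one. Then the orbit of $P$ under $\Mon\cap\SO^0(\Lambda_\R)$ has in its closure every oriented positive plane containing $R$.
\end{theo}

For the period of $X$ the hypothesis is equivalent to $\rho(X)<b_2(X)-2$.

\subsection{Lagrangian fibrations and translations}\label{sect:translations}
Let $Y$ be a projective hyperk\"ahler manifold and $\ell\in\NS(Y)$ a non-zero nef class with $q(\ell)=0$. By \cite[Thm.~1.2]{EM} or \cite{OAIa}, a multiple of $\ell$ is the pull-back of an ample class under a Lagrangian fibration $f\colon Y\to B$. The base is normal, $\mathbb Q$-factorial and of Picard number one \cite{Mat99}.

Let $\tau$ be an automorphism which fixes $\ell$ and acts on $H^2(Y,\Z)$ as a non-trivial unipotent. After passing to a power, $\tau$ satisfies $f\circ\tau=f$ and acts on the smooth fibres by translations, see \cite{AV23}. Over a small ball $U$ of regular values in the smooth locus of $B$, a section and the exponential map give a covering
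\[
e\colon U\times\C^n\longrightarrow f^{-1}(U)
\]
which identifies $f^{-1}(x)$ with $\C^n/Z(x)\Z^{2n}$, for a holomorphic $n\times2n$ matrix $Z$. We can write
\[
\tau(e(x,w))=e(x,w+t(x)),\qquad t(x)=Z(x)\beta(x),
\]
with $t$ holomorphic. The real-analytic map $\beta\colon U\to\R^{2n}$ is the \emph{Betti map} of $\tau$.

\begin{theo}[Amerik--Cantat \cite{AC}]\label{thm:betti}
The Betti map has rank $2n$ at a general point.
\end{theo}

\section{Preliminaries on dynamics}
\subsection{Orbits of planes}
We need to approximate a point in an orbit closure while prescribing the attracting and repelling directions of the group elements used.

\begin{lem}\label{lem:shah}
Let $M$ be a non-degenerate lattice and $\Gamma$ an arithmetic subgroup of $G=\SO^0(M_\R)$. Let $P\subset M_\R$ be an oriented definite plane such that $P^\perp$ has signature $(1,k)$ with $k\geq2$, and let $P'\in\overline{\Gamma P}$. Let $I\subset S(P^\perp)$ and $I'\subset S(P'^\perp)$ be non-empty open sets. Then there are $[\xi]\in I$, $[\xi']\in I'$, elements $\gamma_j\in\Gamma$ and numbers $\lambda_j\to\infty$ such that $\gamma_jP\to P'$ and
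\[
\lambda_j^{-1}\gamma_j\longrightarrow q(\,\cdot\,,\xi)\,\xi',\qquad
\lambda_j^{-1}\gamma_j^{-1}\longrightarrow q(\,\cdot\,,\xi')\,\xi .
\]
\end{lem}
\begin{proof}
The stabiliser of $P$ is $H\times\SO(P)$ with $H=\SO^0(P^\perp)$. The second factor is compact, so $P'=gP$ for some $g\in\overline{\Gamma H}$. Choose $[\xi]\in I$ and $[\xi']\in I'$ with $[g\xi]\neq[\xi']$, and let $a\in H$ be a real-diagonalisable hyperbolic element with repelling point $[\xi]$ and attracting point $[g^{-1}\xi']$.

By Ratner's theorem \cite{Rat}, $\overline{\Gamma H}=\Gamma L$ for a closed connected group $L\supset H$ in which $\Gamma\cap L$ is a lattice. By Shah's theorem \cite[Thm.~1.4]{Sha}, the right translates by $a^{-m}$ of any bounded open piece of the horospherical subgroup of $H$ which they expand become equidistributed in $\Gamma\backslash\Gamma L$. So there are $u_j\to1$ in $H$, integers $m_j\to\infty$ and $\gamma_j\in\Gamma$ with $g_j:=\gamma_ju_ja^{-m_j}\to g$. Then $\gamma_jP=g_jP\to P'$, and $\gamma_j=g_ja^{m_j}u_j^{-1}$ has the stated limit after rescaling $\xi$. The second limit follows by taking adjoints.
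\end{proof}

\subsection{Contractions of the ball}
Let $\B\subset\C^n$ be the unit ball. We will use without further comment that a holomorphic map of a ball into a relatively compact subset has a unique fixed point, which depends holomorphically on parameters.

\begin{theo}[Forn{\ae}ss--Stens{\o}nes, Bera--Verma]\label{thm:basin}
Let $h_k\colon\B\to\B$, $k\geq0$, be injective holomorphic maps with $c|w|\leq|h_k(w)|\leq c'|w|$ for constants $0<c<c'<1$. Then the direct limit of $\B\xrightarrow{h_0}\B\xrightarrow{h_1}\cdots$ is biholomorphic to $\C^n$.
\end{theo}

Indeed, by \cite{FS} the limit is the basin of a uniformly attracting sequence of automorphisms of $\C^n$, see also \cite[Sect.~3]{survey}, and such a basin is biholomorphic to $\C^n$ by \cite{BV}. The lower bound cannot be omitted \cite{For}.

\section{A model without walls}\label{sect:model}
From now on, $X$ satisfies the hypotheses of the main theorem. Let $P$ be its period and $R=P\cap\Lambda$, a lattice of rank at most one. The assumption on the deformation type enters only through the following lemma.

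\begin{lem}\label{lem:lattice}
There is a primitive sublattice $N\subset R^\perp\subset\Lambda$ of signature $(1,4)$ which contains no wall class.
\end{lem}
\begin{proof}
Let $m$ be squarefree, and let five elements of $R^\perp/mR^\perp$ be given which are linearly independent modulo each prime dividing $m$. They have lifts spanning a lattice of signature $(1,4)$, since a non-empty open cone meets every translate of a full lattice. This lattice has index prime to $m$ in its saturation $N$. We may therefore prescribe the five-dimensional subspace $N/pN\subset R^\perp/pR^\perp$ for finitely many primes $p$.

If $b_2\geq11$, then $R^\perp$ contains a primitive non-degenerate sublattice of rank ten. Let $D$ be its discriminant. There are arbitrarily large primes $p$ modulo which $-D$ is a non-zero square, and for these the reduction contains a totally isotropic subspace of dimension five. Taking this subspace for $N/pN$, all squares in $N$ are divisible by $p$. For large $p$ this excludes wall classes, by Theorem~\ref{thm:walls}.

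If $X$ is of generalised Kummer type, then $\Lambda=v^\perp$ for a primitive vector $v$ of square $2n+2$ in a unimodular lattice of rank eight. For every wall class $\delta$, the saturation of $\Z v\oplus\Z\delta$ contains a vector $y$ with $0<q(y,v)<q(v)$, see \cite{Yos} and \cite[Sect.~2]{KLM}. The coefficient of $\delta$ in $y$ cannot be an integer, so $q(\delta,\Lambda)\neq\Z$. Thus $\delta$ spans the radical of $\Lambda/p\Lambda$ for some prime $p$ dividing $2n+2$. For each such $p$ the radical is a line, and $R^\perp$ has rank at least six, so we can choose $N/pN$ not to contain it.
\end{proof}

The space $N_\R^\perp$ has signature $(2,b_2-7)$ and contains $R$. Let $P_0$ be a very general oriented positive plane with $R\subset P_0\subset N_\R^\perp$, and let $Y\in\mathfrak M$ have period $P_0$. Then $\NS(Y)=N$, so $Y$ is projective and its K\"ahler cone is its positive cone. Put
\[
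\Gamma=\{\gamma\in\Mon:\ \gamma|_{N^\perp}=\mathrm{id},\ \gamma|_N\in\SO^0(N_\R)\}.
\]
This is an arithmetic subgroup of $\SO^0(N_\R)$. By Theorem~\ref{thm:torelli} each of its elements is induced by an automorphism of $Y$; we choose one and denote it by the same letter.

By Meyer's theorem $N$ contains a non-zero isotropic class $\ell$, which we may take to be nef. A power of an Eichler transvection gives a non-trivial unipotent $\tau\in\Gamma$ fixing $\ell$. It acts on $S(N_\R)\setminus\{[\ell]\}\cong\R^3$ as a translation. We are now in the situation of Section~\ref{sect:translations}, and we fix the following data.
\begin{itemize}
\item A Ricci-flat K\"ahler form $\omega$ on $Y$ of volume one, with class in $N_\R$.
\item A bounded open ball $V\subset\R^3\subset S(N_\R)$.
\item A coordinate ball $U\subset B$ with covering $e$, on which $\beta$ has rank $2n$ everywhere.
\item Two disjoint closed balls $K_0,K_1\subset U$ of the same radius, and $K=K_0\cup K_1$.
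\end{itemize}
By compactness there are constants $\eps_0,A>0$ such that every map from a connected space to $Y$ whose image meets $f^{-1}(K)$ and has diameter at most $\eps_0$ lifts through $e$ to $U\times\{|w|\leq A\}$.

\section{Hyperbolic automorphisms of the model}
We call an automorphism $\psi$ of $Y$ \emph{transversal} if $\psi[\ell]\in V$ and $\psi^{-1}[\ell]\in V$. The derivatives of such automorphisms are unbounded. The aim of this section is to obtain estimates which nevertheless do not depend on $\psi$, and then to select the finitely many automorphisms that we will use.

\subsection{Uniform inverse branches}
The proof of the following proposition adapts the construction of inverse branches for endomorphisms of projective space, due to Briend--Duval \cite{BD} and Dinh--Sibony \cite[Sect.~1.4]{DS}. The uniformity comes from the triviality of $K_Y$ and the Fujiki relation. We write $\B(b,r)$ for Euclidean balls, and all Lebesgue measures are normalised to have mass one.

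\begin{prop}\label{prop:branches}
There is $\delta>0$ such that for every transversal $\psi$ there is a set $\mathcal G_\psi\subset K\times K$ of measure at least $1-\frac1{400}$ with the following property. For $(b,b')\in\mathcal G_\psi$ there are holomorphic maps $p,p'\colon\B(b,2\delta)\times\B(b',2\delta)\to\C^n$, bounded by $A$, such that
\begin{equation}\label{eq:branch}
\psi\bigl(e(x,p(x,x'))\bigr)=e(x',p'(x,x')).
\end{equation}
\end{prop}
\begin{proof}
All constants below are independent of $\psi$. Put $\ell'=\psi^{-1}\ell$ and $h=\ell+\ell'$. We have $q(h)=2q(\ell,\ell')\geq2$, so $h$ is ample and
\[
F=(f,f\circ\psi)\colon Y\longrightarrow B\times B
\]
is finite, say of degree $d$. The number $\int h^{2n}$ is a constant multiple of $d$. Since $K_Y=0$ and $B$ is $\mathbb Q$-factorial of Picard number one, the class of the ramification divisor $\mathrm{Ram}$ of $F$ is a constant multiple of $h$.

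The function $q(\omega,y)/q(\ell,y)$ is bounded for $[y]\in V$. Applying this to $y=\ell'$ and $y=\psi\ell$, we see that $\Omega=\omega+\psi^*\omega$ satisfies $q(\Omega,h)\leq Cq(h)$. The Fujiki relation gives
\[
\int_Y\Omega\wedge h^{2n-1}=\frac{q(\Omega,h)}{q(h)}\int_Yh^{2n}\leq C'd.
\]
Hence the closed positive $(1,1)$-current $\Theta=\frac1dF_*([\mathrm{Ram}]+\Omega)$ has bounded mass.

Regard $U\times U$ as a subset of $\C^{2n}$. For small $r>0$ and $y\in K\times K$ let $\nu(y)$ be the average, over the complex lines through $y$, of the mass of the slice of $\Theta$ on the disc of radius $r$ centred at $y$. By Crofton's formula, $\nu(y)$ is at most a constant times $r^{2-4n}\|\Theta\|(\B(y,r))$. Fubini's theorem shows that the mean of $\nu$ is $O(r^2)$. Let $0<a\leq1$ be a constant to be chosen. We can fix $r$ such that the set $\mathcal G_\psi$ of regular values $y\in K\times K$ of $F$ with $\nu(y)\leq a/40$ has measure at least $1-\frac1{400}$.

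Let $y\in\mathcal G_\psi$. For at least three quarters of the lines through $y$, the preimage of the corresponding disc $D$ is a smooth curve (by Sard's theorem) and the slice has mass at most $a/10$. So the covering $F^{-1}(D)\to D$ has total ramification at most $d/10$, and $\Omega$-area at most $ad/10$. A component of degree $k\geq2$ has ramification at least $k-1\geq k/2$. Therefore at least $4d/5$ of the components have degree one, and at least $7d/10$ of these have area at most $a$. As $\frac34\cdot\frac7{10}>\frac12$, one of the $d$ local inverses $j$ of $F$ at $y$ extends, with $\Omega$-area at most $a$, to a set of discs $D$ of measure at least $\frac12$.

The $\Omega$-area of $j$ is the area of $(j,\psi\circ j)$ in the fixed K\"ahler manifold $Y\times Y$. Given $\eps>0$, the mean value inequality for holomorphic discs of small area allows us to choose $a$ so that $(j,\psi\circ j)$ maps each of the discs $\frac12D$ to a set of diameter at most $\eps$. In a chart from a fixed finite atlas, expand a coordinate of this map as a series $\sum_k H_k$ of homogeneous polynomials centred at $y$. Cauchy's estimates give $|H_k|\leq C\eps(2/r)^k$, for $k\geq1$, on a subset of measure at least $\frac12$ of the unit sphere. By the inequality of Sibony--Wong \cite{SW}, the same bound multiplied by $c^k$ holds on the whole sphere, where $c\geq1$ depends only on $n$. So the series converges on $\B(y,r/4c)$ and differs from its constant term by at most $C\eps$.

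For small $\eps$ it follows that $j$ extends to a section of $F$ over this ball, and that the images of $j$ and $\psi\circ j$ have diameter at most $\eps_0$. We take $\delta=r/12c$ and lift both maps through $e$.
\end{proof}

We shrink $\delta$ so that the closed $2\delta$-neighbourhoods of $K_0$ and $K_1$ are disjoint and contained in $U$. For $b\in K$ we define a local biholomorphism
\[
e_b\colon2\B\times2\B\longrightarrow Y,\qquad e_b(x,w)=e(b+\delta x,4Aw).
\]

\subsection{Composing with a translation}
A high power of $\tau$ stretches a small ball in the base direction over a whole fundamental domain of the fibre. As in the anti-integrable limit of twist maps \cite{AA}, this produces hyperbolicity.

\begin{prop}\label{prop:shear}
For all sufficiently large $m$ the following holds. If $\psi$ is transversal and $(b,b')\in\mathcal G_\psi$, there are holomorphic maps $u,v\colon2\B\times2\B\to\frac14\overline\B$ such that $\gamma=\psi\circ\tau^m$ satisfies
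\begin{equation}\label{eq:cross0}
\gamma\bigl(e_b(u(w,x'),w)\bigr)=e_{b'}(x',v(w,x')).
\end{equation}
\end{prop}
\begin{proof}
We use the unscaled coordinates of $e$. For $b\in K$ the holomorphic map
\[
t_b(x)=t(x)-Z(x)\beta(b)=Z(x)\bigl(\beta(x)-\beta(b)\bigr)
\]
vanishes at $b$, where it has the invertible differential $Z(b)\circ d\beta$. By compactness there is $\varrho>0$ such that each $t_b$ has a holomorphic right inverse $\kappa_b\colon\B(0,\varrho)\to\B(b,\delta/4)$. Choose $\theta\in[0,1]^{2n}$ with $m\beta(b)-\theta\in\Z^{2n}$. Then
\[
\tau^m(e(x,w))=e\bigl(x,\,w+mt_b(x)+Z(x)\theta\bigr).
\]
For $|w|<8A$ and $x'\in\B(b',2\delta)$ consider the map
\[
x\longmapsto\kappa_b\Bigl(\tfrac1m\bigl(p(x,x')-w-Z(x)\theta\bigr)\Bigr).
\]
The expression in the inner bracket is bounded independently of $\psi$, $b$, $b'$ and $m$. So for large $m$ the map is defined on $\B(b,\delta)$, with values in $\B(b,\delta/4)$. Its fixed point $x=u(w,x')$ satisfies $\tau^m(e(x,w))=e(x,p(x,x'))$. Put $v(w,x')=p'(x,x')$, apply \eqref{eq:branch}, and rescale.
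\end{proof}

Fix such an $m$, large enough that $V$ and $V_+:=\tau^{-m}V$ have disjoint closures. If $\gamma\in\Gamma$ satisfies $\gamma[\ell]\in V$ and $\gamma^{-1}[\ell]\in V_+$, then $\psi=\gamma\circ\tau^{-m}$ is transversal. In this case we say that the pairs in $\mathcal G_\psi$ are \emph{good for $\gamma$}.

\subsection{A recurrent set of planes}
Let $\mathcal Q$ be the manifold of oriented negative definite planes in $N_\R$. Each $Q\in\mathcal Q$ defines a circle $S(Q^\perp)$ in the three-sphere $S(N_\R)$. For isotropic $y\in N_\R$ put $|y|=|q(\omega,y)|$; on the isotropic cone this is comparable to a norm. The next result provides a recurrent compact set, in the spirit of Moreira and Yoccoz \cite{MY}.

\begin{prop}\label{prop:recurrent}
There are a compact set $\mathcal R\subset\mathcal Q$ with non-empty interior and a finite set $\Sigma\subset\Gamma$ such that:
\begin{enumerate}
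\item for every $Q\in\mathcal R$ there is $\gamma\in\Sigma$ with $\gamma Q\in\mathcal R$;
\item every $\gamma\in\Sigma$ satisfies $\gamma[\ell]\in V$ and $\gamma^{-1}[\ell]\in V_+$;
\item if $\gamma\in\Sigma$ and $[y]\in\overline V_+$, then $\gamma^{-1}[y]\in V_+$ and $|\gamma^{-1}y|\geq2|y|$.
\end{enumerate}
\end{prop}
\begin{proof}
We first show that $\Gamma$ has only countably many orbit closures in $\mathcal Q$. Let $Q\in\mathcal Q$ and $H=\SO^0(Q^\perp)\cong\SO^0(1,2)$. As in the proof of Lemma~\ref{lem:shah}, we have $\overline{\Gamma Q}=\Gamma LQ$ for a closed connected group $L\supset H$ in which $\Gamma\cap L$ is a lattice. The decomposition
\[
\mathfrak{so}(N_\R)=\mathfrak{so}(Q^\perp)\oplus(Q^\perp\otimes Q)\oplus\mathfrak{so}(Q)
\]
shows that either $L=\SO^0(E)$ for a subspace $E\supset Q^\perp$, or $L=\SO^0(E)\times\SO(Q)$ with $E=Q^\perp$. Thus $LQ$ is determined by $E$, up to a choice of orientation. The space $E$ is spanned by fixed lines of loxodromic elements of the lattice $\Gamma\cap L$, so there are only countably many possibilities for it.

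Let $\mathcal O\subset\mathcal Q$ be the non-empty open set of planes whose circle meets both $V$ and $V_+$. Choose a continuous function $\chi\geq0$, not identically zero, with compact support in $\mathcal O$. The function $Q\mapsto\sup_{\Gamma Q}\chi$ takes countably many values, so it omits some $c$ with $0<c<\max\chi$. Set $\mathcal R=\{\chi\geq c\}$.

For $Q\in\mathcal R$ we then have $\sup_{\Gamma Q}\chi>c$, so $\chi(Q')>c$ for some $Q'\in\Gamma Q$. Apply Lemma~\ref{lem:shah} to $Q$ and $Q'$, with $I=S(Q^\perp)\cap V_+$ and $I'=S(Q'^\perp)\cap V$. Distinct isotropic lines in $N_\R$ are never orthogonal. Hence $q(\ell,\xi)\neq0$, and $q(\,\cdot\,,\xi')$ has no zero on the compact set $\overline V_+\cup\{[\ell]\}$. It follows that for large $j$ the element $\gamma_j$ satisfies (ii), (iii) and $\chi(\gamma_jQ)>c$. The last inequality persists in a neighbourhood of $Q$, and finitely many such neighbourhoods cover $\mathcal R$.
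\end{proof}

\section{Transporting hyperbolicity along deformations}
Let $\mathcal Y\to\mathrm{Def}(Y)$ be the universal deformation, with fibres $Y_s$ and $Y_0=Y$. We identify $s$ with its period $P_s$. The symplectic forms $\sigma_s$ are normalised by $q(\sigma_s,\overline\sigma_0)=1$, and we extend $\omega$ to a smooth family $\omega_s$ of Ricci-flat K\"ahler forms of volume one.

By universality, each $\gamma\in\Sigma$ extends for small $s$ to a holomorphic family of isomorphisms $\gamma_s\colon Y_s\to Y_{\gamma s}$. Since $\gamma$ fixes the class of $\sigma_0$, we have $\gamma_s^*\sigma_{\gamma s}=\sigma_s$.

\subsection{Crossings}
On any relatively compact subset of $U\times\C^n$ the map $e$ extends to a holomorphic family of local biholomorphisms $e_s$ with values in $Y_s$. Indeed, the graph of $e$ has a Stein neighbourhood in $U\times\C^n\times\mathcal Y$ by \cite{Siu}. There the coordinate vector fields of $\mathrm{Def}(Y)$ lift to holomorphic fields tangent to the last factor, and their flows define $e_s$. Rescaling as before, we obtain maps $e_{s,b}\colon2\B\times2\B\to Y_s$ for $b\in K$ and small $s$. Moreover, for small $s$,
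\begin{equation}\label{eq:disjoint}
e_{s,b}(\B\times\B)\cap e_{s,b'}(\B\times\B)=\emptyset\qquad\text{if }b\in K_0,\ b'\in K_1.
\end{equation}

The following statement says that $\gamma_s$ is a crossed mapping in the sense of Hubbard and Oberste-Vorth \cite{HO}, except that our charts need not be injective.

\begin{lem}\label{lem:persist}
For all sufficiently small $s$, all $\gamma\in\Sigma$ and all pairs $(b,b')$ good for $\gamma$, there are holomorphic maps $u_s,v_s\colon\B\times\B\to\frac12\B$ with
\[
\gamma_s\bigl(e_{s,b}(u_s(w,x'),w)\bigr)=e_{\gamma s,b'}(x',v_s(w,x')).
\]
\end{lem}
\begin{proof}
Let $u,v$ be as in \eqref{eq:cross0}. The set $\Sigma$ is finite, and the maps $e_s$ are invertible on balls of a fixed radius. Hence
\[
\gamma_s\bigl(e_{s,b}(u(w,y),w)\bigr)=e_{\gamma s,b'}\bigl(y+\eta_1(w,y),\,v(w,y)+\eta_2(w,y)\bigr)
\]
for holomorphic maps $\eta_1,\eta_2$ on $2\B\times2\B$ which tend to zero with $s$, uniformly in all the data. Assume $|\eta_i|<\frac14$. For $w,x'\in\B$ let $y\in2\B$ be the fixed point of $y\mapsto x'-\eta_1(w,y)$, and put $u_s(w,x')=u(w,y)$ and $v_s(w,x')=v(w,y)+\eta_2(w,y)$.
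\end{proof}

\subsection{Stable manifolds}
\begin{defin}
We call $s$ \emph{admissible} if the orthogonal projection of $P_s$ to $N_\R$ is contained in a plane $Q\in\mathcal R$.
\end{defin}

\begin{prop}\label{prop:local}
Let $s$ be admissible and sufficiently small. Then $Y_s$ has an irrational isotropic nef class $\alpha\in N_\R$, Ricci-flat K\"ahler forms $\omega_k$ of volume one whose classes converge projectively to $\alpha$, and uncountably many disjoint entire Lagrangians $\varphi$ of infinite volume with $\varphi^*\omega_k\to0$ locally uniformly.
\end{prop}
\begin{proof}
\emph{Step 1: the chain of isomorphisms.}
Write $[\sigma_s]=z'+z$ with $z'\in N_\C^\perp$ and $z\in(Q_0)_\C$, where $Q_0\in\mathcal R$. By Proposition~\ref{prop:recurrent} we can choose $\gamma_0,\gamma_1,\ldots\in\Sigma$ such that $Q_{k+1}=\gamma_kQ_k$ lies in $\mathcal R$ for all $k$. Put $\Gamma_k=\gamma_{k-1}\cdots\gamma_0$ and $s_k=\Gamma_ks$. The period $s_k$ is represented by $z'+\Gamma_kz$. Since $\mathcal R$ is compact, $-q$ is uniformly comparable to the square of a fixed norm on the planes $Q_k$. Hence $\|\Gamma_kz\|\leq C\|z\|$, with $C$ depending only on $\mathcal R$.

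Thus, if $s$ is small enough, all $s_k$ lie in a compact neighbourhood of $0$ on which \eqref{eq:disjoint} and Lemma~\ref{lem:persist} hold. The isomorphisms $g_k=(\gamma_k)_{s_k}\colon Y_{s_k}\to Y_{s_{k+1}}$ are uniformly bi-Lipschitz, because $\Sigma$ is finite. Set
\[
G_k=g_{k-1}\circ\cdots\circ g_0\colon Y_s\to Y_{s_k},\qquad\omega_k=G_k^*\omega_{s_k}.
\]

\emph{Step 2: the class $\alpha$.}
By Proposition~\ref{prop:recurrent}~(iii) the compact sets $\Gamma_k^{-1}\overline V_+$ are nested. Let $[\alpha]$ lie in their intersection. Then $|\Gamma_k\alpha|\leq2^{-k}|\alpha|$, so $\Gamma_k\alpha\to0$, and no non-zero multiple of $\alpha$ is integral. The number $q(\alpha,\sigma_s)=q(\Gamma_k\alpha,\sigma_{s_k})$ must vanish, so $\alpha$ has type $(1,1)$ on $Y_s$. Likewise $q(\alpha,\omega_k)\to0$, while $q(\omega_k)$ is a positive constant. Any limit of $[\omega_k]/\|[\omega_k]\|$ is therefore a nef class orthogonal to $\alpha$, and by the Hodge index theorem it is a multiple of $\alpha$. So the classes $[\omega_k]$ converge projectively to $\alpha$, which is nef after a change of sign.

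\emph{Step 3: the boxes.}
Say that two points $(b^0,b^1)$ and $(b'^0,b'^1)$ of $K_0\times K_1$ are $k$-compatible if all four pairs $(b^i,b'^j)$ are good for $\gamma_k$. This fails on a subset of $(K_0\times K_1)^2$ of measure at most $\frac1{100}$. Hence the set $E_k$ of points whose $k$-compatible successors have measure at least $\frac9{10}$ itself has measure at least $\frac9{10}$. By induction we choose $(b_k^0,b_k^1)\in E_k$ such that the $k$-th point is $k$-compatible with the next one.

Let $\epsilon\in\{0,1\}^{\mathbb N}$ be any sequence. Put $b_k=b_k^{\epsilon_k}$ and $e_k=e_{s_k,b_k}$. Lemma~\ref{lem:persist} gives holomorphic maps $u_k,v_k\colon\B\times\B\to\frac12\B$ with
\[
g_k\bigl(e_k(u_k(w,x'),w)\bigr)=e_{k+1}(x',v_k(w,x')).
\]

\emph{Step 4: local stable manifolds.}
Fix $k$ and $w_k=w\in\B$, and consider the equations
\[
x_j=u_j(w_j,x_{j+1}),\qquad w_{j+1}=v_j(w_j,x_{j+1})\qquad(j\geq k)
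\]
for sequences $(x_j,w_{j+1})_{j\geq k}$ in $\frac12\overline\B\times\frac12\overline\B$. A holomorphic map $\B\times\B\to\frac12\B\subset\B$ contracts Kobayashi distances by a factor $\frac12$. So the right-hand sides define a contraction for the supremum of the Kobayashi distances, and there is a unique solution. It depends holomorphically on $w$, being a uniform limit of iterates. Define
\[
\iota_k\colon\B\to Y_{s_k},\quad\iota_k(w)=e_k(x_k,w),\qquad h_k\colon\B\to\tfrac12\B,\quad h_k(w)=w_{k+1}.
\]
These maps depend only on $\epsilon_k,\epsilon_{k+1},\ldots$, and uniqueness gives
\begin{equation}\label{eq:conj}
g_k\circ\iota_k=\iota_{k+1}\circ h_k.
\end{equation}

\emph{Step 5: the entire Lagrangian.}
The points $c_0=0$, $c_{k+1}=h_k(c_k)$ lie in $\frac12\B$. We reparametrise the $k$-th ball by an automorphism moving $c_k$ to $0$. These automorphisms range over a compact set, and afterwards $h_k(0)=0$ and $h_k(\B)\subset\frac45\B$. By the Schwarz lemma,
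\begin{equation}\label{eq:schwarz}
|h_k(w)|\leq\tfrac45|w|\qquad(w\in\B).
\end{equation}
Each $\iota_k$ parametrises the graph of a bounded holomorphic map in the chart $e_k$. Hence there is $0<r<1$ such that the maps $\iota_k|_{r\B}$ are uniformly bi-Lipschitz embeddings. As the $g_k$ are uniformly bi-Lipschitz, \eqref{eq:conj} yields $|h_k(w)-h_k(w')|\geq c|w-w'|$ on $r\B$, with $c>0$ independent of $k$.

By Theorem~\ref{thm:basin} the direct limit of the maps $h_k\colon r\B\to r\B$ is $\C^n$. The embeddings $G_k^{-1}\circ\iota_k|_{r\B}$ are compatible by \eqref{eq:conj}, so they define an injective holomorphic immersion
\[
\varphi_\epsilon\colon\C^n\longrightarrow Y_s.
\]
On the $j$-th ball we have $G_k\circ\varphi_\epsilon=\iota_k\circ h_{k-1}\circ\cdots\circ h_j$. By \eqref{eq:schwarz} and Cauchy's estimates, the differential of this map tends to zero uniformly as $k\to\infty$. Consequently $\varphi_\epsilon^*\omega_k\to0$ locally uniformly. For the same reason the form $\varphi_\epsilon^*\sigma_s=(G_k\circ\varphi_\epsilon)^*\sigma_{s_k}$, which does not depend on $k$, is zero.

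\emph{Step 6: disjointness and volume.}
If $y\in\varphi_\epsilon(\C^n)$, then $G_k(y)\in e_k(\B\times\B)$ for all large $k$. By \eqref{eq:disjoint}, sequences which differ at infinitely many places give disjoint Lagrangians. So we obtain uncountably many disjoint ones.

Let $D_\epsilon=\iota_0(r\B)$ be the initial ball for the sequence $\epsilon$. Its volume is bounded below independently of $\epsilon$. Since $G_k(D_\epsilon)\subset e_k(\B\times\B)$ for all $k\geq0$, the balls $D_\epsilon$ are pairwise disjoint. Suppose that $\epsilon'$ agrees with $\epsilon$ from the $k$-th place on. Then $G_k(D_{\epsilon'})\subset\iota_k(\B)$, where $\iota_k$ belongs to $\epsilon$. By \eqref{eq:schwarz} the whole ball $\B$ is mapped into $r\B$ after finitely many further steps, so $D_{\epsilon'}\subset\varphi_\epsilon(\C^n)$. There are infinitely many such $\epsilon'$, and hence $\varphi_\epsilon(\C^n)$ has infinite volume.
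\end{proof}

\section{Entire Lagrangians}
It remains to identify $X$ with an admissible deformation of the model.

\begin{theo}\label{thm:main}
Let $X$ be a hyperk\"ahler manifold with $\rho(X)<b_2(X)-2$, which satisfies $b_2(X)\geq11$ or is of generalised Kummer type. Then $X$ has round lines, and for every non-empty open set $I$ of round lines there exist
\begin{enumerate}
\item an irrational nef class $\alpha$ with $[\alpha]\in I$,
\item Ricci-flat K\"ahler forms $\omega_k$ of volume one whose classes converge projectively to $\alpha$,
\item uncountably many injective holomorphic immersions $\varphi\colon\C^n\to X$ with disjoint images of infinite volume, such that $\varphi^*\sigma=0$ and $\varphi^*\omega_k\to0$ locally uniformly.
\end{enumerate}
\end{theo}
\begin{proof}
The first assertion is Lemma~\ref{lem:round}. Let $P$, $R$, $N$ and $Y$ be as in Section~\ref{sect:model}. Choose a plane in the interior of $\mathcal R$, with basis $x_1,x_2$. Choose an oriented basis $y_1,y_2$ of $P_0$, where $y_1$ generates $R$ if $R\neq0$. For small $\eps>0$ put
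\[
P_*=\begin{cases}\langle y_1+\eps x_1,\ y_2+\eps x_2\rangle&\text{if }R=0,\\ \langle y_1,\ y_2+\eps x_2\rangle&\text{if }R\neq0.\end{cases}
\]
We take $\eps$ so small that Proposition~\ref{prop:local} applies to all admissible periods near $P_*$. If $R\neq0$, we also arrange that $P_*\cap\Lambda=R$, which excludes only countably many $\eps$.

By Theorem~\ref{thm:orbits}, Lemma~\ref{lem:shah} applies to the group $\Mon\cap\SO^0(\Lambda_\R)$ and the planes $P$ and $P_*$. We use the given set $I$ and the set $I'=S(P_*^\perp)\setminus S(N_\R)$. The latter is non-empty, since $\dim P_*^\perp\geq5$ and $P_*^\perp\neq N_\R$. We obtain $[\xi]\in I$, $[\xi']\in I'$ and monodromy operators $\mu_j$ such that $s_j:=\mu_jP\to P_*$ and
\begin{equation}\label{eq:limit}
\lambda_j^{-1}\mu_j^{-1}\longrightarrow q(\,\cdot\,,\xi')\,\xi .
\end{equation}

We claim that $s_j$ is admissible for large $j$. If $R=0$, its projection to $N_\R$ is a plane close to $\langle x_1,x_2\rangle$, and the claim is clear. If $R\neq0$, the lattice vectors $\mu_jy_1\in\mu_jP$ have constant square and lie in a convergent sequence of positive planes. So they form a finite set, and for large $j$ they lie in $P_*\cap\Lambda=R$. Then $\mu_jP$ contains $y_1$, and its projection to $N_\R$ is a line close to $\R x_2$. Such a line lies in a plane of $\mathcal R$.

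The K\"ahler classes $[\omega_{s_j}]$ converge to a positive vector of $P_*^\perp$, which is not orthogonal to $\xi'$. By \eqref{eq:limit}, the classes $\mu_j^{-1}[\omega_{s_j}]$ converge projectively to $\xi$. They lie in the positive cone of $X$, and $[\xi]$ is round, so they are K\"ahler for large $j$. By Theorem~\ref{thm:torelli}, $\mu_j$ is then induced by an isomorphism $X\to Y_{s_j}$.

Proposition~\ref{prop:local} now gives (ii) and (iii) for the irrational nef class $\alpha=\mu_j^{-1}\alpha_j$, where $\alpha_j\in N_\R$ is the class found on $Y_{s_j}$. Every limit of the lines $[\alpha_j]$ belongs to $S(P_*^\perp)\cap S(N_\R)$. It is therefore different from $[\xi']$, and hence not orthogonal to $\xi'$. By \eqref{eq:limit} the lines $[\mu_j^{-1}\alpha_j]$ converge to $[\xi]$, so (i) holds for large $j$.
\end{proof}

The types $\mathrm{K3}^{[n]}$ and $\mathrm{OG10}$ have $b_2\geq22$, and an $n$-dimensional subvariety of $X$ has finite volume. So the Corollary stated in the introduction follows. In its situation there are no walls, and the classes $\alpha$ are dense in the whole boundary of the K\"ahler cone.

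\begin{rem}
Some restriction on the Picard number is needed for (i), since for $\rho(X)=b_2(X)-2$ the nef cone can be rational polyhedral. In the maximal case, however, $\NS(X)$ has rank at least five and so represents zero. A birational model of $X$ then carries a rational isotropic nef class, see \cite[Sect.~2]{KLV}, and hence a Lagrangian fibration. Thus every hyperk\"ahler manifold of the deformation types considered here is bimeromorphic to one which admits a Lagrangian immersion of $\C^n$.
\end{rem}

\end{document}
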